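\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\newcommand{\bc}{\mathfrak b}
\newcommand{\HH}{\mathscr H}
\newcommand{\ZZ}{\mathscr Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\girth}{girth}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

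\begin{document}

\title[Expanders for Hadamard spaces of finite depth]{Expanders with respect to Hadamard spaces of finite depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
One sequence of $3$-regular graphs $\{G_n\}_{n=1}^\infty$ is shown to be an expander sequence with respect to every Hadamard space whose singularities are nested to a finite depth $k$. The Poincar\'e constant is $O(k\log^7k)$, whatever the dimension. The space constructed by Mendel and Naor has depth at most $2$, and the Euclidean cone over any complete $CAT(1)$ Riemannian manifold has depth at most $1$. With respect to an arbitrary Hadamard space the Poincar\'e constant of $G_n$ is $O(\log|V_{G_n}|)$, and it is bounded whenever that space admits any expander sequence. On the other hand, some expanders with respect to all spaces of depth $k$ fail to be expanders with respect to a space of dimension $O(k)$. The proofs condition a barycenter on one random coordinate at a time.
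\end{abstract}

\maketitle

{\footnotesize\tableofcontents}

\section{Introduction}

All graphs below are finite and undirected, and may have loops and multiple edges. The vertex set and edge set of a graph $G$ are written $V_G$ and $E_G$. The notation $A\lesssim B$ stands for $A\le CB$ with a universal constant $C$, and subscripts on $\lesssim$ list parameters on which $C$ may depend.

For a regular graph $G$ and a metric space $(X,d_X)$, the Poincar\'e constant $\gamma(G,d_X^2)$ is the least $\gamma\in[0,\infty]$ for which all $f:V_G\to X$ obey
\begin{equation}\label{eq:gamma}
\frac1{|V_G|^2}\sum_{u,v\in V_G}d_X(f(u),f(v))^2\le\frac{\gamma}{|E_G|}\sum_{\{u,v\}\in E_G}d_X(f(u),f(v))^2.
\end{equation}
Regular graphs of a common degree whose sizes tend to infinity form an \emph{expander sequence with respect to $X$} if their Poincar\'e constants are bounded. We then say that $X$ \emph{admits an expander}. The case $X=\R$ is the classical notion.

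A Hadamard space is a complete $CAT(0)$ space. Gromov~\cite{Gro} and Kondo~\cite{Kon} showed that a classical expander sequence need not be one with respect to a Hadamard space. Answering a question from~\cite{NS}, Mendel and Naor~\cite[Thm.~1.1]{MN15} proved that such a space may still admit an expander. They built a Hadamard space $X$ that has a $3$-regular expander sequence, although a random $d$-regular graph $H$ on $N$ vertices asymptotically almost surely satisfies
\begin{equation}\label{eq:random}
\gamma(H,d_X^2)\gtrsim(\log_dN)^2.
\end{equation}
Their $X$ is the Euclidean cone over a family of graphs that are selected so that small subsets embed into $L_1$.

Here we replace this particular space by all Hadamard spaces whose singularities are nested finitely many times. By a \emph{Hadamard cone} we mean the Euclidean cone over a complete $CAT(1)$ space. Its apex is denoted $o$, and $T_pX$ is the tangent cone of $X$ at $p$; see Section~\ref{sec:cones}.

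\begin{definition}\label{def:depth}
Given a family $\ZZ$ of Hadamard spaces, let $\HH_0(\ZZ)\subseteq\HH_1(\ZZ)\subseteq\cdots$ be the smallest isometry-invariant classes of Hadamard spaces that obey the following rules.
\begin{enumerate}
\item[(D1)] $\HH_0(\ZZ)$ contains all Hilbert spaces and all members of $\ZZ$.
\item[(D2)] $\HH_k(\ZZ)$ is closed under finite $\ell_2$ products, ultralimits, and passage to closed convex subsets.
\item[(D3)] If $T_pX\in\HH_k(\ZZ)$ for every $p\in X$, then $X\in\HH_k(\ZZ)$.
\item[(D4)] If $C$ is a Hadamard cone and $T_vC\in\HH_k(\ZZ)$ for every $v\ne o$, then $C\in\HH_{k+1}(\ZZ)$.
\end{enumerate}
Write $\HH_k=\HH_k(\emptyset)$. The \emph{depth} of $X$ is the least $k$ with $X\in\HH_k$, and is infinite if there is none.
\end{definition}

Hadamard manifolds have depth $0$. The cone over a disjoint union of complete $CAT(1)$ Riemannian manifolds has depth at most $1$, even if their dimensions are unbounded. Depth never exceeds dimension (Lemma~\ref{lem:examples}), so the space of~\cite{MN15} has depth at most $2$.

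\begin{theorem}\label{thm:main}
There are simple $3$-regular graphs $\{G_n\}_{n=1}^\infty$ with $|V_{G_n}|=6\cdot2^n$ such that every Hadamard space $X$ has the following properties.
\begin{enumerate}
\item[(i)] If $X$ has depth at most $k$, where $k\ge2$, then $\sup_n\gamma(G_n,d_X^2)\lesssim k(\log k)^7$.
\item[(ii)] With no assumption on $X$, we have $\gamma(G_n,d_X^2)\lesssim\log|V_{G_n}|$ for every $n$.
\item[(iii)] If $X$ admits an expander, then $\sup_n\gamma(G_n,d_X^2)<\infty$.
\end{enumerate}
\end{theorem}

The case $k=2$ of (i), together with~\eqref{eq:random}, contains the theorem of Mendel and Naor. Assertion (ii) says that, in the worst case over all Hadamard spaces, $G_n$ is quadratically better than a random regular graph. Assertion (iii) says that no other sequence is an expander sequence with respect to more Hadamard spaces.

The qualitative part of (i) is an instance of a general principle: forming a cone does not destroy the existence of expanders.

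\begin{theorem}\label{thm:permanence}
Suppose that the members of $\ZZ$ have a common expander sequence $\{F_n\}_{n=1}^\infty$, in the sense that $\sup_n\sup_{Z\in\ZZ}\gamma(F_n,d_Z^2)<\infty$. Then every space in $\bigcup_k\HH_k(\ZZ)$ admits an expander. In particular, a Hadamard cone admits an expander if its tangent cones away from the apex have a common one.
\end{theorem}

The separation found in~\cite{MN15} also recurs at arbitrarily large depth.

\begin{theorem}\label{thm:hierarchy}
For every $k\in\N$ there are a Hadamard space $X$ of dimension $O(k)$, which therefore admits an expander, and regular graphs $\{H_n\}_{n=1}^\infty$ of a common degree with $|V_{H_n}|\to\infty$, such that
\[
\sup_n\sup_{Z\in\HH_k}\gamma(H_n,d_Z^2)\lesssim1\qquad\text{and}\qquad\lim_{n\to\infty}\gamma(H_n,d_X^2)=\infty.
\]
\end{theorem}

The main idea is the following. Take a function of many independent variables with values in a cone, with barycenter at the apex, and reveal the variables one by one. While the conditional barycenter stays at the apex, no variance is lost on average. When it leaves the apex, we pay for one variable and pass to a tangent cone of smaller depth. Thus only $k$ variables have to be paid for in full, and a classical expander acting on the individual variables accounts for the rest. The resulting finite graph is good enough to start a zigzag iteration.

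\medskip

\noindent{\bf Previous work.} Every classical expander sequence is one with respect to Hadamard manifolds and trees~\cite{Wan,IN}, $CAT(0)$ cube complexes~\cite{FT}, and spaces of finite Nagata dimension~\cite{NS}. Beyond such targets, the closest earlier work is~\cite{MN15}. Its method was extended from squared distances to distances by Eskenazis, Mendel and Naor~\cite{EMN26}. Altschuler, Dodos, Tikhomirov and Tyros~\cite{ADTT} gave a probabilistic construction of expanders with respect to random regular graphs. By~\cite{EMN19}, some metric spaces embed coarsely into no Hadamard space, but that result does not produce expanders.

Several of our tools are borrowed. Passing to the tangent cone at a barycenter is due to Wang~\cite{Wan}, and the local-to-global step in Section~\ref{sec:hierarchy} is a variant of arguments in~\cite{Wan,IN}. Section~\ref{sec:zigzag} is a form of the zigzag iteration of Reingold, Vadhan and Wigderson~\cite{RVW}, as adapted to metric targets in~\cite{MN13,MN14}. The idea of combining countably many such iterations appears in~\cite{MN14}. Revealing one variable at a time is a standard way to analyze high-dimensional expanders; see e.g.~\cite{AL}.

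\medskip

\noindent{\bf Roadmap.} Section~\ref{sec:app} gives examples and an application. Section~\ref{sec:prem} collects the tools. Theorems~\ref{thm:main} and~\ref{thm:permanence} are deduced from them in Section~\ref{sec:proofs}, assuming one proposition whose proof occupies Section~\ref{sec:symmetric}. Theorem~\ref{thm:hierarchy} is proved in Section~\ref{sec:hierarchy}.

\section{Average distances under an upper curvature bound}\label{sec:app}

Dimension means Kleiner's geometric dimension~\cite{Kle}. Thus a space of dimension $0$ is discrete, and the spaces of directions of a space of dimension at most $k\ge1$ have dimension at most $k-1$.

\begin{lemma}\label{lem:examples}
Let $Y$ be a complete $CAT(1)$ space. If its tangent cones lie in $\HH_k$, then $\Cone(Y)\in\HH_{k+1}$. If $\dim Y\le k$, then its tangent cones lie in $\HH_k$. In particular, Hadamard spaces of dimension at most $k$ lie in $\HH_k$.
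\end{lemma}

\begin{proof}
For $s>0$ the tangent cone of $\Cone(Y)$ at $(s,y)$ is $\R\times T_yY$, so the first claim follows from (D2) and (D4). The second is proved by induction on $k$. If $k=0$ the tangent cones are points. Otherwise they are points or cones over complete $CAT(1)$ spaces of dimension at most $k-1$, and the first claim applies. The last claim follows from (D3).
\end{proof}

\begin{corollary}\label{cor:manifolds}
Let $M$ be a closed connected Riemannian manifold of any dimension, with sectional curvature at most $1$ and injectivity radius at least $\pi$. Let $H$ be a connected simple graph that contains a cycle, with shortest-path metric $d_H$. Then
\[
\sup_n\gamma(G_n,d_M^2)\lesssim\diam(M)^2\qquad\text{and}\qquad\sup_n\gamma(G_n,d_H^2)\lesssim\Big(\frac{\diam(H)}{\girth(H)}\Big)^2.
\]
\end{corollary}

\begin{proof}
Let $Y$ be either $M$ or the metric graph obtained from $H$ by giving each edge length $2\pi/\girth(H)$. Then $Y$ is $CAT(1)$ (see~\cite[II.1A.6, II.4.16]{BH}), and $\Cone(Y)\in\HH_2$ by Lemma~\ref{lem:examples}. The distance between $(1,y)$ and $(1,y')$ in the cone is within a universal factor of $\min\{\pi,d_Y(y,y')\}$. Now apply Theorem~\ref{thm:main}(i).
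\end{proof}

The reverse of~\eqref{eq:gamma} holds with constant $4$ in every metric space. Hence, when the bounds in Corollary~\ref{cor:manifolds} are $O(1)$, the mean squared distance among any $N=|V_{G_n}|$ points is determined up to a constant factor by $3N/2$ distance queries that are fixed in advance. Compare~\cite{BGS} and~\cite[Sec.~2]{MN15}.

\subsection{What remains open}
We do not decide whether every Hadamard space admits an expander. By Theorem~\ref{thm:main}(iii), this is a question about the single sequence $\{G_n\}_{n=1}^\infty$. A counterexample must have infinite depth, and the best bound that we prove for all Hadamard spaces is Theorem~\ref{thm:main}(ii).

\section{Preliminaries}\label{sec:prem}

From now on $(X,d)$ is a Hadamard space. All probability spaces are finite, and finite sets carry the uniform measure unless another one is specified.

\subsection{Barycenters}
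For $f,g:\Omega\to X$ put
\[
d_2(f,g)^2=\E\,d(f,g)^2,\qquad\Var(f)=\min_{z\in X}\E\,d(f,z)^2.
\]
The minimum is attained at a unique point $\bc(f)$, the barycenter, which lies in the closed convex hull of $f(\Omega)$. We use three standard inequalities~\cite{Stu}. For all $z,z_1,\dots,z_4\in X$,
\begin{gather}
\E\,d(f,z)^2\ge\Var(f)+d(\bc(f),z)^2,\label{eq:variance}\\
d(\bc(f),\bc(g))\le\E\,d(f,g),\label{eq:contraction}\\
d(z_1,z_3)^2+d(z_2,z_4)^2\le d(z_1,z_2)^2+d(z_2,z_3)^2+d(z_3,z_4)^2+d(z_4,z_1)^2.\label{eq:quad}
\end{gather}
If $x,y\in\Omega$ are independent, then~\eqref{eq:variance} and the triangle inequality give
\begin{equation}\label{eq:pairs}
2\Var(f)\le\E\,d(f(x),f(y))^2\le4\Var(f),\qquad\sqrt{\Var(f)}\le\sqrt{\Var(g)}+d_2(f,g).
\end{equation}

\subsection{Euclidean cones and tangent cones}\label{sec:cones}
The space $\Cone(Y)$ is $[0,\infty)\times Y$ with $\{0\}\times Y$ collapsed to the apex $o$. For $u=(s,y)$ and $v=(t,y')$ one sets
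\[
|u|=s,\qquad\langle u,v\rangle=st\cos\min\{\pi,d_Y(y,y')\},\qquad d(u,v)^2=|u|^2+|v|^2-2\langle u,v\rangle.
\]
If $Y$ is a complete $CAT(1)$ space then $\Cone(Y)$ is a Hadamard space~\cite[II.3.14]{BH}. The tangent cone $T_pX$ is the cone over the completed space of directions at $p$, and it is a Hadamard cone~\cite[II.3.19]{BH}. The map $\log_p:X\to T_pX$ sends $z$ to the vector of length $d(p,z)$ that points towards $z$. It is $1$-Lipschitz.

\begin{lemma}\label{lem:cone}
If $p=\bc(f)$ then $\Var(\log_p\circ f)=\Var(f)$. If $X$ is a Hadamard cone, $\bc(f)=o$, and $f_a$ denotes $f$ conditioned on the value $a$ of some random variable, then
\begin{equation}\label{eq:pythagoras}
\Var(f)=\E_a\Var(f_a)+\E_a|\bc(f_a)|^2.
\end{equation}
\end{lemma}

\begin{proof}
By the minimality of $p$ and the first variation formula~\cite[II.3.6]{BH}, we have $\E\langle\log_pf,v\rangle\le0$ for every $v\in T_pX$. So the apex is the barycenter of $\log_p\circ f$, which gives the first claim.

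For any map $g$ into a Hadamard cone, the polynomial $\E|g|^2-2t\,\E\langle g,\bc(g)\rangle+t^2|\bc(g)|^2$ attains its minimum over $t\ge0$ at $t=1$, where it equals $\Var(g)$. Hence $\E|g|^2=\Var(g)+|\bc(g)|^2$. Apply this to $f$ and to each $f_a$.
\end{proof}

A \emph{Poincar\'e inequality} on a probability space $\Omega$ is an inequality of the form
\[
\Var(f)\le\sum_{x,y\in\Omega}w_{xy}\,d(f(x),f(y))^2
\]
with fixed coefficients $w_{xy}\ge0$. The space $X$ \emph{satisfies} it if it holds for all $f:\Omega\to X$.

\begin{lemma}\label{lem:closure}
A Poincar\'e inequality that is satisfied by $T_{\bc(f)}X$ holds for $f$. The class of Hadamard spaces that satisfy a given collection of Poincar\'e inequalities is closed under the operations in {\rm(D2)} and {\rm(D3)}.
\end{lemma}

\begin{proof}
Composition with $\log_{\bc(f)}$ preserves the left side and does not increase the right side. This proves the first claim and treats (D3). Both sides are additive over products, and are unchanged when $f$ is viewed as a map into a closed convex subset. If $f$ is an ultralimit of maps $f_i$, then the right side passes to the limit, and the ultralimit of the points $\bc(f_i)$ shows that $\Var(f)\le\lim\Var(f_i)$.
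\end{proof}

\subsection{Tuples of permutations}
For $f:\Omega\to X$ and a permutation $\sigma$ of $\Omega$, let $\|\sigma\|_f=d_2(f\circ\sigma,f)$. Then $\|\sigma^{-1}\|_f=\|\sigma\|_f$ and $\|\sigma\tau\|_f\le\|\sigma\|_f+\|\tau\|_f$. If $\sigma$ and $\tau$ are commuting involutions, then averaging~\eqref{eq:quad} over the images of the quadruples $(x,\sigma x,\sigma\tau x,\tau x)$ gives
\begin{equation}\label{eq:commuting}
\|\sigma\tau\|_f^2\le\|\sigma\|_f^2+\|\tau\|_f^2.
\end{equation}
For a tuple $\cS=(\sigma_1,\dots,\sigma_b)$ of permutations of $\Omega$, put $\cE_\cS(f)=\frac1b\sum_i\|\sigma_i\|_f^2$. Let $\beta(\cS,X)$ be the least $\beta$ such that $\Var(f)\le\beta\,\cE_\cS(f)$ for every $f:\Omega\to X$.

\begin{lemma}\label{lem:graphs}
Every tuple $\cS$ of $b\ge2$ permutations of $\Omega$ yields a simple $3$-regular graph $G$ with $2b|\Omega|$ vertices such that $\gamma(G,d_X^2)\lesssim_b1+\beta(\cS,X)$ for all $X$. Conversely, every $d$-regular graph $G$ yields a tuple $\cG$ of $d$ permutations of $V_G$ such that $\beta(\cG,X)\le\gamma(G,d_X^2)$ for all $X$.
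\end{lemma}

\begin{proof}
On $\Omega\times\mathbb Z_{2b}$, join $(x,i)$ to $(x,i+1)$ for every $i$, and to $(\sigma_ix,i+b)$ for $1\le i\le b$. Given $F:V_G\to X$, let $\e^2$ be its mean squared edge length, and let $f=F(\cdot,0)$. By the triangle inequality, $d_2(F(\cdot,i),f)\lesssim_b\e$ and $\|\sigma_i\|_f\lesssim_b\e$ for all $i$. Now use~\eqref{eq:pairs}. For the converse, K\"onig's theorem expresses the adjacency matrix of $G$ as a sum of $d$ permutation matrices.
\end{proof}

The \emph{lazy walk} of $\cS$ applies at each step a uniformly random member of the $4b$-tuple that consists of $\cS$, the inverses of its members, and $2b$ copies of the identity. Let $\cS^{[t]}$ be the tuple of all $(4b)^t$ products of $t$ such steps. The next lemma is a version of the nonlinear spectral calculus of~\cite{MN13}.

\begin{lemma}\label{lem:calculus}
If $t\in\N$ and $t\ge12\beta(\cS,X)$, then $\beta(\cS^{[t]},X)\le2$.
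\end{lemma}

\begin{proof}
Let $x_0,x_1,\dots$ be the lazy walk, started from a uniform point. Put $f_0=f$, and let $f_{j+1}(x)$ be the barycenter of $f_j(x_1)$ given $x_0=x$. Write $e_j=\E\,d(f_j(x_1),f_{j+1}(x_0))^2$. By minimality and reversibility,
\[
e_{j+1}\le\E\,d(f_{j+1}(x_1),f_j(x_0))^2=e_j.
\]
Applying~\eqref{eq:variance} conditionally on $x_0,\dots,x_{t-j-1}$, we get
\[
\E\,d(f_j(x_{t-j}),f(x_0))^2\ge e_j+\E\,d(f_{j+1}(x_{t-j-1}),f(x_0))^2\qquad(0\le j<t).
\]
Summation yields $\cE_{\cS^{[t]}}(f)\ge te_{t-1}+d_2(f,f_t)^2$. Laziness gives $d_2(f_{t-1},f_t)^2\le2e_{t-1}$, and therefore
$\cE_\cS(f_t)=2\,\E\,d(f_t(x_1),f_t(x_0))^2\le12e_{t-1}$. By~\eqref{eq:pairs},
\[
\Var(f)\le24\beta(\cS,X)e_{t-1}+2d_2(f,f_t)^2\le2\cE_{\cS^{[t]}}(f).\qedhere
\]
\end{proof}

\subsection{A zigzag iteration}\label{sec:zigzag}

\begin{definition}
A \emph{seed} is a pair $(\cB,K)$, where $\cB$ is a tuple of $b$ permutations of a finite set $B$, and $K\in\N$ satisfies $(8b)^{1600K}\le|B|$. It is \emph{good for $X$} if $\beta(\cB,X)\le K$. It is \emph{binary} if $B=\{0,1\}^h$ for some $h$.
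\end{definition}

\begin{proposition}\label{prop:zigzag}
Let $(\cB,K)$ be a seed, $s\in\N$, and $\Omega_0$ a nonempty set with $|\Omega_0|\le|B|$. There is a tuple $\cS$ of $2b$ permutations of $B^s\times\Omega_0$ such that $\beta(\cS,X)\le132K$ whenever the seed is good for $X$.
\end{proposition}

\begin{proof}
Suppose that $\cW$ is a tuple of at most $|B|$ permutations of a set $\Omega$ with $\beta(\cW,X)\le2$. Assign to each $u\in B$ a member $w_u$ of $\cW$, using each member at least $|B|/(2|\cW|)$ times. Define a permutation of $B\times\Omega$ by $\rho(u,x)=(u,w_ux)$. Let $\cS$ consist of $\cB$, acting on the first coordinate, and $b$ copies of $\rho$.

Given $f:B\times\Omega\to X$, put $g(u,x)=\bc(f(\cdot,x))$ and $\delta=d_2(f,g)$. Then $\delta^2\le K\cE_\cB(f)$. Since $g$ depends only on $x$, we have $\Var(g)\le4\|\rho\|_g^2\le4(\|\rho\|_f+2\delta)^2$. Hence
\[
\Var(f)\le2\Var(g)+2\delta^2\le16\|\rho\|_f^2+66\delta^2\le132K\cE_\cS(f).
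\]
The tuple $\cS^{[1600K]}$ has at most $|B|$ members, and by Lemma~\ref{lem:calculus} it can serve as $\cW$ on $B\times\Omega$. Perform this step $s$ times, starting with the $|\Omega_0|$ powers of a cyclic permutation of $\Omega_0$. None of the choices depends on $X$.
\end{proof}

\subsection{Seeds for spaces of finite depth}
The following proposition supplies the seeds. It is proved in Section~\ref{sec:symmetric}.

\begin{proposition}\label{prop:base}
Let $\cG$ be a tuple of $d$ permutations of a set $\Sigma$, where $\ell=\log_2|\Sigma|\ge1$. Suppose that $\Lambda\ge1$ and $\beta(\cG,Z)\le\Lambda$ for every $Z\in\ZZ\cup\{\R\}$. Let $j\in\N$ and $m=2^j+1$. Then there is a tuple $\cB$ of $d+3$ permutations of $\Sigma^m$ such that for every $k$ and every $X\in\HH_k(\ZZ)$,
\[
\beta(\cB,X)\lesssim_{d,\Lambda}2^jj^2+k(j^2+\ell^2).
\]
\end{proposition}

The point is that the right side can be made much smaller than $\log_2|\Sigma^m|=m\ell$.

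\section{Proof of Theorem~\ref{thm:main} and Theorem~\ref{thm:permanence}}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:permanence}}
We may assume that $\{F_n\}_{n=1}^\infty$ is a classical expander sequence. This is automatic if some member of $\ZZ$ contains a nontrivial segment, and otherwise any classical expander sequence can be used. Lemma~\ref{lem:graphs} then provides $d$, $\Lambda$ and arbitrarily large sets $\Sigma$ as in Proposition~\ref{prop:base}.

Let $X\in\HH_k(\ZZ)$, and choose $j$ with $\ell^2\le2^j<2\ell^2$. Then $\beta(\cB,X)\le K$ for an integer $K\lesssim_{d,\Lambda,k}(\ell\log\ell)^2$, whereas $\log_2|\Sigma^m|\ge\ell^3$. So for large $\ell$ the pair $(\cB,K)$ is a seed that is good for $X$. Proposition~\ref{prop:zigzag} and Lemma~\ref{lem:graphs} produce an expander sequence with respect to $X$.\qed

\subsection{Simulating many permutations by three}
Let $c_1,c_2,\dots$ be binary words of lengths $r_i=2\lfloor\log_2i\rfloor+1$, none of which is a prefix of another. For instance, precede the binary expansion of $i$ by $\lfloor\log_2i\rfloor$ zeros. For $a\in\{0,1\}^n$ let $T_a$ be the translation $x\mapsto x+a$ modulo $2$.

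\begin{lemma}\label{lem:merge}
For each $i$ with $r_i\le n$, let $\sigma_i$ be a permutation of $\{0,1\}^n$ of the form $\mathrm{id}\times\sigma_i'$, where $\sigma_i'$ permutes $\{0,1\}^{n-r_i}$. There is a triple $\cS$ of permutations of $\{0,1\}^n$ such that every $f:\{0,1\}^n\to X$ satisfies the following, with $\e^2=\cE_\cS(f)$.
\begin{enumerate}
\item[(a)] $\|T_a\|_f\lesssim r\e$ if $a$ is supported on the first $r$, or on the last $r$, coordinates.
\item[(b)] $\|\sigma_i\|_f\lesssim i\log(2i)\,\e$ for every $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Define $P(x)=\sigma_i(x)$ if $x$ begins with $c_i$, and $P(x)=x$ if $x$ begins with none of these words. This is a permutation. Let $\cS$ consist of $P$, the cyclic shift of the coordinates, and the flip of the first coordinate. The translations in (a) are words of length at most $3r$ in the last two and their inverses, which proves (a).

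For (b), let $x^*$ be $x$ with its first $r_i$ coordinates replaced by $c_i$. Then $(\sigma_ix)^*=P(x^*)$. Summing over all $a$ supported on the first $r_i$ coordinates, we get
\[
\E\,d(f(x),f(x^*))^2\le\sum_a\|T_a\|_f^2\lesssim2^{r_i}r_i^2\e^2.
\]
The same bound holds with $\sigma_ix$ in place of $x$. Also $\E\,d(f(x^*),f(P(x^*)))^2\le2^{r_i}\|P\|_f^2$. The triangle inequality along $x,x^*,P(x^*),\sigma_ix$ gives (b), because $2^{r_i}\le2i^2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\

\smallskip
\noindent{\bf Step 1: binary seeds.} For every even $\ell$, the Margulis construction on $(\mathbb Z_{2^{\ell/2}})^2$ (see~\cite[Sec.~8]{HLW}) gives a tuple $\cG$ of four permutations of $\{0,1\}^\ell$ with $\beta(\cG,\R)\lesssim1$. Apply Proposition~\ref{prop:base} with $\ZZ=\emptyset$ and $\ell=Lj^2$, where $L$ is an even integer. We obtain a tuple $\cB_j$ of seven permutations of $\{0,1\}^{h_j}$, where $h_j=(2^j+1)Lj^2$. For a universal $C\in\N$ that does not depend on $L$,
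\begin{equation}\label{eq:good}
X\in\HH_k\ \text{ and }\ k\le\frac{2^j}{(Lj)^2}\quad\implies\quad\beta(\cB_j,X)\le K_j:=C2^jj^2.
\end{equation}
Fix $L=9600C$. Since $\log_256<6$, the pair $\mathfrak s_j=(\cB_j,K_j)$ is a binary seed.

Next, every $X$ that admits an expander has a good binary seed. Indeed, Lemma~\ref{lem:graphs} gives $d$, $\Lambda$, and tuples $\cG$ of $d$ permutations of arbitrarily large sets $V$ with $\beta(\cG,X)\le\Lambda$. View $V$ as a subset of $\{0,1\}^h$ with $2^h<2|V|$, and extend these permutations by the identity. Add an involution $\iota$ that maps the complement of $V$ into $V$. With $z=\bc(f|_V)$,
\[
\Var(f)\le\E\,d(f,z)^2\le3\,\E[\1_V\,d(f,z)^2]+2\|\iota\|_f^2\le3\Lambda\cE_\cG(f)+2\|\iota\|_f^2.
\]
So the enlarged tuple has $\beta\lesssim_{d,\Lambda}1$, and it gives a good seed once $V$ is large.

\smallskip
\noindent{\bf Step 2: the graphs.} There are countably many binary seeds. Give each of them a set of $2b$ indices, where $b$ is its number of permutations, as follows. The seed $\mathfrak s_j$ receives the $j$th batch of $14$ among the positive integers congruent to $2$ modulo $3$. The other binary seeds receive pairwise disjoint sets of multiples of $3$. Let $i(\mathfrak s)$ be the largest index of $\mathfrak s$, so that $i(\mathfrak s_j)\le42j$.

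Fix $n$. For a seed $\mathfrak s$ on $\{0,1\}^h$, write $r=r_{i(\mathfrak s)}$. If $n\ge r+h$, then $n-r=sh+h_0$ with $s\ge1$ and $0\le h_0<h$. In this case let the $\sigma_i$ indexed by $\mathfrak s$ be the $2b$ permutations from Proposition~\ref{prop:zigzag}, with $\Omega_0=\{0,1\}^{h_0}$, acting on the last $n-r$ coordinates.

The indices congruent to $1$ are used when $n$ exceeds a universal constant $n_0$. Let $J$ be the integer with $n/4<2^J\le n/2$. Let $\sigma_1$ shift the last $n-1$ coordinates cyclically by $2^J$ places. For $0\le t<J$, let $\sigma_{3t+4}$ exchange the last $2^t$ coordinates with the $2^t$ that precede them. We choose $n_0$ so that $r_{3t+4}\le n/2$ for all these $t$.

All other $\sigma_i$ are the identity. Let $\cS_n$ be the triple from Lemma~\ref{lem:merge}, and let $G_n$ be its graph from Lemma~\ref{lem:graphs}. It has $6\cdot2^n$ vertices, and it remains to bound $\beta(\cS_n,X)$. Fix $f:\{0,1\}^n\to X$ and write $\e^2=\cE_{\cS_n}(f)$.

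\smallskip
\noindent{\bf Step 3: assertion (ii).} By~\eqref{eq:pairs} it suffices to show that $\|T_a\|_f\lesssim\sqrt n\,\e$ for every $a$. For $n\le n_0$ this follows from Lemma~\ref{lem:merge}(a), so let $n>n_0$. Let $\psi_t$ be the maximum of $\|T_a\|_f$ over those $a$ that are supported on the last $2^t$ coordinates. Then $\psi_0\lesssim\e$. Splitting $a$ into two halves and using~\eqref{eq:commuting},
\[
\psi_{t+1}^2\le\psi_t^2+\big(\psi_t+2\|\sigma_{3t+4}\|_f\big)^2\le2\big(\psi_t+2\|\sigma_{3t+4}\|_f\big)^2.
\]
Consequently, by Lemma~\ref{lem:merge}(b),
\[
2^{-J/2}\psi_J\le\psi_0+2\sum_{t<J}2^{-t/2}\|\sigma_{3t+4}\|_f\lesssim\e.
\]
The images of the last $2^J$ coordinates under $\sigma_1^0,\dots,\sigma_1^3$ cover all coordinates but the first. Hence every $a$ satisfies $\|T_a\|_f\lesssim\psi_J+\|\sigma_1\|_f+\e\lesssim\sqrt n\,\e$.

\smallskip
\noindent{\bf Step 4: assertions (i) and (iii).} Let $\mathfrak s=(\cB,K)$ be a seed on $\{0,1\}^h$ that is good for $X$. Put $i=i(\mathfrak s)$ and $r=r_i$. We claim that for every $n$,
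\begin{equation}\label{eq:final}
\beta(\cS_n,X)\lesssim h+Ki^2\log^2(2i).
\end{equation}
If $n<r+h$, this follows from Step 3. Otherwise take independent $x,y\in\{0,1\}^n$, and let $x'$ agree with $y$ on the first $r$ coordinates and with $x$ elsewhere. By Lemma~\ref{lem:merge}(a), $\E\,d(f(x),f(x'))^2\lesssim r^2\e^2$. Apply Proposition~\ref{prop:zigzag} with the first $r$ coordinates held fixed, average over them, and use Lemma~\ref{lem:merge}(b). This gives $\E\,d(f(x'),f(y))^2\lesssim Ki^2\log^2(2i)\e^2$, and~\eqref{eq:final} follows.

Assertion (iii) follows from~\eqref{eq:final} and Step 1. For (i), take the least $j$ with $k\le2^j/(Lj)^2$. Then $j\lesssim\log k$ and $h_j+K_j\lesssim k(\log k)^4$. By~\eqref{eq:good} the seed $\mathfrak s_j$ is good for $X$, and for this seed the right side of~\eqref{eq:final} is $O(k(\log k)^7)$.\qed

\section{Poincar\'e inequalities for symmetric functions}\label{sec:symmetric}

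Let $\Sigma,\cG,\Lambda,\ZZ$ be as in Proposition~\ref{prop:base}. For $f:\Sigma^m\to X$ and a coordinate $i$, define
\[
\cE_i(f)=\E\,d(f(x),f(x'))^2,\qquad\cD_i(f)=\E\,d(f(x),f(x''))^2.
\]
Here $x$ is uniform, $x'$ is obtained by applying a random member of $\cG$ to $x_i$, and $x''$ is obtained by resampling $x_i$. Call $g:\Sigma^m\to X$ \emph{symmetric} if it is invariant under permutations of the coordinates. For such $g$ these quantities do not depend on $i$, and we write $\cE(g)$ and $\cD(g)$.

\begin{lemma}\label{lem:key}
If $X\in\HH_k(\ZZ)$, then for every $m\in\N$ and every symmetric $g:\Sigma^m\to X$,
\begin{equation}\label{eq:key}
\Var(g)\le32\Lambda m\,\cE(g)+4k\,\cD(g).
\end{equation}
\end{lemma}

\begin{proof}
Denote the conclusion by $(I_k)$. It is a collection of Poincar\'e inequalities on the quotient probability spaces $\Sigma^m/S_m$, and it implies $(I_{k+1})$. By Lemma~\ref{lem:closure}, only the rules (D1) and (D4) have to be checked.

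For (D1), consider the $m$ commuting involutions of $\Sigma^m\times\Sigma^m$ that exchange $x_i$ and $y_i$. Applying~\eqref{eq:commuting} to the function $(x,y)\mapsto g(x)$ gives $2\Var(g)\le m\cD(g)$. If $X$ is a Hilbert space or lies in $\ZZ$, then $\beta(\cG,X)\le\Lambda$, and so $\cD(g)\le4\Lambda\cE(g)$. Thus $(I_0)$ holds.

For (D4), let $C$ be a Hadamard cone such that $T_vC$ satisfies $(I_k)$ for every $v\ne o$. We prove $(I_{k+1})$ for $C$ by induction on $m$. If $m=1$ then $\Var(g)\le\frac12\cD(g)$. Let $m\ge2$. If $\bc(g)\ne o$ then Lemma~\ref{lem:closure} applies, so assume that $\bc(g)=o$.

For $a\in\Sigma$ put $g_a=g(a,\cdot)$, and let $U=\{a\in\Sigma:\bc(g_a)\ne o\}$. Use Lemma~\ref{lem:closure} for $a\in U$, and the inductive hypothesis for $a\notin U$, to get
\[
\Var(g_a)\le32\Lambda(m-1)\cE(g_a)+4\big(k+1-\1_U(a)\big)\cD(g_a).
\]
Since $g$ is symmetric, $\E_a\cE(g_a)=\cE(g)$ and $\E_a\cD(g_a)=\cD(g)$. In view of~\eqref{eq:pythagoras}, it is therefore enough to show that
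\begin{equation}\label{eq:goal}
\E_a|\bc(g_a)|^2\le32\Lambda\cE(g)+4\,\E_a\big[\1_U(a)\cD(g_a)\big].
\end{equation}
Let $a,a'\in\Sigma$ be independent. Suppose that $\varphi:\Sigma\to\R$ satisfies $|\varphi(s)-\varphi(t)|\le\lambda\,d_2(g_s,g_t)$ for all $s,t\in\Sigma$. Since $\beta(\cG,\R)\le\Lambda$, we then have
\begin{equation}\label{eq:scalar}
\E(\varphi(a)-\varphi(a'))^2\le2\Lambda\lambda^2\cE(g).
\end{equation}

\smallskip
\noindent{\bf Case 1:} $|U|\le|\Sigma|/2$. Take $\varphi(a)=|\bc(g_a)|$. By~\eqref{eq:contraction} we may use $\lambda=1$. Since $\varphi$ vanishes outside $U$,
\[
\E\varphi(a)^2\le2\,\E\big[(\varphi(a)-\varphi(a'))^2\1_{\Sigma\setminus U}(a')\big]\le4\Lambda\cE(g).
\]

\smallskip
\noindent{\bf Case 2:} $|U|>|\Sigma|/2$. For fixed $a$, the maps $(a',y)\mapsto g(a,y)$ and $(a',y)\mapsto g(a',y)$ have barycenters $\bc(g_a)$ and $o$. Hence $\E_a|\bc(g_a)|^2\le\cD(g)$, by~\eqref{eq:contraction}. Now take $\varphi(a)=\sqrt{\cD(g_a)}$. By the triangle inequality we may use $\lambda=2$ in~\eqref{eq:scalar}, so
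\begin{align*}
\cD(g)=\E\varphi(a)^2&\le2\,\E\big[\varphi(a)^2\1_U(a')\big]\\
&\le4\,\E\big[\varphi(a')^2\1_U(a')\big]+4\,\E(\varphi(a)-\varphi(a'))^2\\
&\le4\,\E_a\big[\1_U(a)\cD(g_a)\big]+32\Lambda\cE(g).
\end{align*}
In both cases~\eqref{eq:goal} holds.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:base}]
Implicit constants in this proof may depend on $d$ and $\Lambda$. Index the $m$ coordinates by $\{*\}\cup\{0,1\}^j$. Let $\cB$ consist of $\cG$, acting on the coordinate $*$, and three permutations of the coordinates. Two of them fix $*$ and act on $\{0,1\}^j$ as the cyclic shift and as the flip of the first bit. The third transposes $*$ and $(0,\dots,0)$.

Fix $f:\Sigma^m\to X$ and write $\e^2=\cE_\cB(f)$. Each transposition $(*\,w)$ is a word of length at most $4j+1$ in these three permutations and their inverses, and $(w\,w')=(*\,w)(*\,w')(*\,w)$. So every transposition $\tau$ of coordinates satisfies $\|\tau\|_f\lesssim j\e$. Every $\pi\in S_m$ is a product of two involutions, and each involution is a product of disjoint transpositions. By~\eqref{eq:commuting}, it follows that $\|\pi\|_f^2\lesssim mj^2\e^2$.

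Let $g(x)$ be the barycenter of $\pi\mapsto f(\pi x)$, where $\pi\in S_m$ is uniform. Then $g$ is symmetric, and~\eqref{eq:contraction} gives
\[
d_2(f,g)^2\lesssim mj^2\e^2,\qquad\cE(g)\le\max_i\cE_i(f),\qquad\cD(g)\le\max_i\cD_i(f).
\]
Conjugation by the transposition $(*\,i)$ shows that
\[
\cE_i(f)\lesssim\cE_*(f)+j^2\e^2\lesssim j^2\e^2\qquad\text{and}\qquad\cD_i(f)\lesssim\cD_*(f)+j^2\e^2.
\]
The lazy walk of $\cG$ has nonnegative spectrum and spectral gap at least $1/(4\Lambda)$. So after $O(\Lambda\ell)$ steps all of its transition probabilities are at least $1/(2|\Sigma|)$. The triangle inequality along this walk gives $\cD_*(f)\lesssim\ell^2\e^2$. Finally, by~\eqref{eq:pairs} and Lemma~\ref{lem:key},
\[
\Var(f)\le2\Var(g)+2d_2(f,g)^2\lesssim\big(mj^2+k(j^2+\ell^2)\big)\e^2.\qedhere
\]
\end{proof}

\section{Does expansion at a given depth imply expansion at all depths?}\label{sec:hierarchy}

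The answer is negative, as we now show by proving Theorem~\ref{thm:hierarchy}. The graphs come from quotients of Bruhat--Tits buildings, and we first treat their links.

\subsection{Grassmannians}
Let $V$ be a finite vector space over $\mathbb F_2$, and let $\Gr_b(V)$ be the set of its $b$-dimensional subspaces, where $1\le b\le\dim V$. Choose $H\in\Gr_{b-1}(V)$ uniformly. Given $H$, choose $P,P'\in\Gr_b(V)$ uniformly and independently among the subspaces that contain $H$. For $f:\Gr_b(V)\to X$ put $\mathcal F(f)=\E\,d(f(P),f(P'))^2$.

\begin{lemma}\label{lem:grassmann}
If $X\in\HH_k$, then $\Var(f)\le(8k+65-2^{7-b})\mathcal F(f)$ for all $V$, $b$ and $f$.
\end{lemma}

\begin{proof}
For $b=1$ we have $\Var(f)\le\frac12\mathcal F(f)$ in every Hadamard space. For $b\ge2$, let $w\in V$ be a uniform nonzero vector, and let $f_w$ be the restriction of $f$ to the subspaces that contain $w$. We identify these with $\Gr_{b-1}(V/\langle w\rangle)$. The triple $(H,P,P')$ for this smaller Grassmannian is the original triple conditioned on $w\in H$. Hence $\E_w\mathcal F(f_w)=\mathcal F(f)$.

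We also need the following sampling bound. If $1\le s\le\dim V$, $Q\in\Gr_s(V)$ is uniform, and $\varphi$ takes values in a Hilbert space, then
\begin{equation}\label{eq:sampling}
\E_w\big\|\E[\varphi(Q)\mid w\in Q]-\E\varphi\big\|^2\le\frac{\Var(\varphi)}{2^s-1}.
\end{equation}
Indeed, this averaging operator composed with its adjoint is the transition operator of the walk $w\to Q\to w'$. That walk stays put with probability $1/(2^s-1)$, and otherwise moves to a uniformly random different nonzero vector. So its nontrivial eigenvalue is at most $1/(2^s-1)$.

By Lemma~\ref{lem:closure}, only (D1) and (D4) have to be checked. If $X$ is a Hilbert space, then~\eqref{eq:sampling} gives $\Var(f)\le\E_w\Var(f_w)+\Var(f)/(2^b-1)$. By induction on $b$, this yields $\Var(f)\le(1-2^{-b})\mathcal F(f)$, which settles (D1).

Let $C$ be a Hadamard cone whose tangent cones away from the apex satisfy the assertion for $k$. We prove it for $C$ and $k+1$ by induction on $b$. As before, we may assume that $b\ge2$ and $\bc(f)=o$. With $U=\{w:\bc(f_w)\ne o\}$,
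\begin{equation}\label{eq:grass induction}
\Var(f_w)\le\big(8(k+1-\1_U(w))+65-2^{8-b}\big)\mathcal F(f_w).
\end{equation}
Write $\delta=d(f(P),f(P'))$, and put $p(w)=\E[\delta\mid w\in P]$ and $q(w)=\E[\delta\mid w\in H]$. Then $q(w)^2\le\mathcal F(f_w)$. Applying~\eqref{eq:sampling} to $\E[\delta\mid P]$ and to $\E[\delta\mid H]$, we get $\E(p-q)^2\le2^{4-b}\mathcal F(f)$.

We claim that $|\bc(f_w)|\le2p(w)$. Condition on the event $w\in P\setminus H$, whose probability given $w\in P$ is at least $\frac12$. Then $P$ is uniform among the subspaces that contain $w$, and the law of $P'$ is invariant under the stabilizer of $w$ in $GL(V)$. The probability that $w\in P'$ now equals $\Pr[w\in P'\mid w\notin H]$, which is at most its unconditional value. The stabilizer has at most two orbits on $\Gr_b(V)$, distinguished by whether the subspace contains $w$. So replacing $P'$ by $P$ with a suitable independent probability makes it uniform on $\Gr_b(V)$. Since $\bc(f)=o$, inequality~\eqref{eq:contraction} gives $|\bc(f_w)|\le\E[\delta\mid w\in P\setminus H]\le2p(w)$.

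It follows that
\[
\E_w|\bc(f_w)|^2\le4\,\E[\1_Up^2]\le8\,\E_w\big[\1_U(w)\mathcal F(f_w)\big]+2^{7-b}\mathcal F(f).
\]
Adding the average of~\eqref{eq:grass induction} and using~\eqref{eq:pythagoras} completes the induction.
\end{proof}

From now on fix $k\in\N$, and set $\eta=1/24$ and $r=4(8k+65)/\eta^2$.

\begin{lemma}\label{lem:link}
Let $\dim V=3r$, and let $P\subseteq L$ be a uniformly random pair of subspaces of dimensions $r$ and $2r$. If $X\in\HH_k$, $f:\Gr_r(V)\to X$ and $h:\Gr_{2r}(V)\to X$, then $z=\bc(h)$ satisfies
\[
\E\,d(f(P),z)^2+\E\,d(h(L),z)^2\le\tfrac32\,\E\,d(f(P),h(L))^2.
\]
\end{lemma}

\begin{proof}
Extend the pair to a uniformly random flag $P=Q_r\subseteq\dots\subseteq Q_{2r}=L$, with $\dim Q_j=j$. Let $\varphi_r(P)$ be the barycenter of $h(L)$ given $P$. Inductively, let $\varphi_{j+1}(Q)$ be the barycenter of $\varphi_j$ over the hyperplanes of $Q$. Put
\[
a_j=\E\,d(\varphi_j(Q_j),h(L))^2,\qquad e_j=\E\,d(\varphi_j(Q_j),\varphi_{j+1}(Q_{j+1}))^2.
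\]
By~\eqref{eq:variance}, applied conditionally on $Q_{j+1}$ and $L$, we have $a_j\ge e_j+a_{j+1}$. So some $j\in\{r,\dots,2r-1\}$ has $e_j\le a_r/r$. The triangle inequality gives $\mathcal F(\varphi_{j+1})\le4e_j$, and hence $\Var(\varphi_{j+1})\le\eta^2a_r$ by Lemma~\ref{lem:grassmann}. Therefore
\[
\Var(h)\le\big(\sqrt{a_{j+1}}+\eta\sqrt{a_r}\big)^2\le(1+3\eta)a_r.
\]
Two more applications of~\eqref{eq:variance}, now conditionally on $P$, show that
\[
\E\,d(\varphi_r,z)^2\le\Var(h)-a_r\le3\eta a_r,\qquad a_r+d_2(f,\varphi_r)^2\le\E\,d(f(P),h(L))^2.
\]
Since $(s+t)^2\le\frac32s^2+3t^2$, we conclude that
\[
\E\,d(f,z)^2+\Var(h)\le\tfrac32d_2(f,\varphi_r)^2+(1+12\eta)a_r\le\tfrac32\,\E\,d(f(P),h(L))^2.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:hierarchy}}
Let $\Delta$ be the Bruhat--Tits building of $SL_{3r}(\mathbb Q_2)$; see~\cite{AB}. It is a locally finite $CAT(0)$ complex of dimension $3r-1$, whose vertices have types in $\mathbb Z_{3r}$. The link of a vertex of type $t$ is the flag complex of the proper nonzero subspaces of $\mathbb F_2^{3r}$, where subspaces of dimension $s$ correspond to neighbors of type $t+s$.

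By~\cite{BoH}, the group $SL_{3r}(\mathbb Q_2)$ contains a cocompact lattice. This lattice preserves types. It is finitely generated and linear, hence residually finite. So it has normal subgroups $\Gamma_n$ of finite index whose nontrivial elements move every point of $\Delta$ by at least $R_n$, where $R_n\to\infty$. After discarding finitely many $n$, each $\Delta_n=\Gamma_n\backslash\Delta$ is a finite simplicial complex with the same links as $\Delta$.

Let $H_n$ be the subgraph of the $1$-skeleton of $\Delta_n$ induced on the vertices of types $0$, $r$ and $2r$. It is regular of degree $2|\Gr_r(\mathbb F_2^{3r})|$, and $|V_{H_n}|\to\infty$. It is connected, because adjacent chambers share a vertex of one of these types.

Let $Z\in\HH_k$ and $f:V_{H_n}\to Z$. Choose a uniformly random triangle of $H_n$, with vertex $x_i$ of type $ir$ for $i\in\mathbb Z_3$, and put
\[
\mathcal T(f)=\sum_{i\in\mathbb Z_3}\E\,d(f(x_{i+1}),f(x_{i+2}))^2.
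\]
This is three times the mean squared edge length of $f$. Take $i$ whose summand is at most $\mathcal T(f)/3$. Given $x_i$, the pair $(x_{i+1},x_{i+2})$ is distributed as $(P,L)$. At each vertex of type $ir$, replace the value of $f$ by the point that Lemma~\ref{lem:link} provides for its link. The new map $f'$ satisfies
\[
\mathcal T(f')\le\big(1+\tfrac32\big)\frac{\mathcal T(f)}3=\frac56\,\mathcal T(f).
\]
The triangle inequality through $f(x_{i+1})=f'(x_{i+1})$ also gives $d_2(f,f')^2\lesssim\mathcal T(f)$. Iterating, we obtain maps that converge to a limit within distance $O(\sqrt{\mathcal T(f)})$ of $f$. The limit has $\mathcal T=0$, so it is constant. Hence $\Var(f)\lesssim\mathcal T(f)$, which means that $\gamma(H_n,d_Z^2)\lesssim1$.

It remains to construct $X$, which we do as in~\cite{Gro,Kon}. Equip $\Delta_n$ with the metric $\min\{\pi,4\pi d_{\Delta_n}/R_n\}$. Let $Y$ be the disjoint union of these spaces, placed at mutual distance $\pi$. Balls of radius $R_n/4$ in $\Delta_n$ are isometric to balls in $\Delta$, so $Y$ is a complete $CAT(1)$ space. Thus $X=\Cone(Y)$ is a Hadamard space of dimension $3r=O(k)$. It admits an expander, by Lemma~\ref{lem:examples} and Theorem~\ref{thm:main}.

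The map $v\mapsto(1,v)$ sends the endpoints of each edge of $H_n$ to points of $X$ at distance $O_r(1/R_n)$. Fix $t>0$. The number of vertices in a ball of radius $t$ in $\Delta_n$ is bounded independently of $n$. So for large $n$, at least half of the pairs of vertices of $H_n$ are at distance at least $t$ in $\Delta_n$, and their images are at distance $\gtrsim t/R_n$. Therefore $\liminf_n\gamma(H_n,d_X^2)\gtrsim_rt^2$ for every $t$, as required.\qed

\begin{thebibliography}{EMN26}

\bibitem[AB]{AB} P.~Abramenko and K.~S. Brown. \emph{Buildings: Theory and Applications}. Springer, 2008.

\bibitem[AL]{AL} V.~L. Alev and L.~C. Lau. Improved analysis of higher order random walks and applications. In \emph{STOC}, 2020.

\bibitem[ADTT]{ADTT} D.~J. Altschuler, P.~Dodos, K.~Tikhomirov and K.~Tyros. Discrete Poincar\'e inequalities and universal approximators for random graphs. arXiv:2506.17433.

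\bibitem[BGS]{BGS} K.~Barhum, O.~Goldreich and A.~Shraibman. On approximating the average distance between points. In \emph{APPROX--RANDOM}, 2007.

\bibitem[BoH]{BoH} A.~Borel and G.~Harder. Existence of discrete cocompact subgroups of reductive groups over local fields. \emph{J. Reine Angew. Math.} 298, 1978.

\bibitem[BH]{BH} M.~R. Bridson and A.~Haefliger. \emph{Metric Spaces of Non-Positive Curvature}. Springer, 1999.

\bibitem[EMN19]{EMN19} A.~Eskenazis, M.~Mendel and A.~Naor. Nonpositive curvature is not coarsely universal. \emph{Invent. Math.} 217, 2019.

\bibitem[EMN26]{EMN26} A.~Eskenazis, M.~Mendel and A.~Naor. An optimal algorithm for average distance in typical regular graphs. In \emph{SODA}, 2026. arXiv:2510.18722.

\bibitem[FT]{FT} K.~Fujiwara and T.~Toyoda. Random groups have fixed points on $CAT(0)$ cube complexes. \emph{Proc. Amer. Math. Soc.} 140, 2012.

\bibitem[Gro]{Gro} M.~Gromov. Random walk in random groups. \emph{Geom. Funct. Anal.} 13, 2003.

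\bibitem[HLW]{HLW} S.~Hoory, N.~Linial and A.~Wigderson. Expander graphs and their applications. \emph{Bull. Amer. Math. Soc.} 43, 2006.

\bibitem[IN]{IN} H.~Izeki and S.~Nayatani. Combinatorial harmonic maps and discrete-group actions on Hadamard spaces. \emph{Geom. Dedicata} 114, 2005.

\bibitem[Kle]{Kle} B.~Kleiner. The local structure of length spaces with curvature bounded above. \emph{Math. Z.} 231, 1999.

\bibitem[Kon]{Kon} T.~Kondo. $CAT(0)$ spaces and expanders. \emph{Math. Z.} 271, 2012.

\bibitem[MN13]{MN13} M.~Mendel and A.~Naor. Spectral calculus and Lipschitz extension for barycentric metric spaces. \emph{Anal. Geom. Metr. Spaces} 1, 2013.

\bibitem[MN14]{MN14} M.~Mendel and A.~Naor. Nonlinear spectral calculus and super-expanders. \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} 119, 2014.

\bibitem[MN15]{MN15} M.~Mendel and A.~Naor. Expanders with respect to Hadamard spaces and random graphs. \emph{Duke Math. J.} 164, 2015. arXiv:1306.5434.

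\bibitem[NS]{NS} A.~Naor and L.~Silberman. Poincar\'e inequalities, embeddings, and wild groups. \emph{Compos. Math.} 147, 2011.

\bibitem[RVW]{RVW} O.~Reingold, S.~Vadhan and A.~Wigderson. Entropy waves, the zig-zag graph product, and new constant-degree expanders. \emph{Ann. of Math.} 155, 2002.

\bibitem[Stu]{Stu} K.-T. Sturm. Probability measures on metric spaces of nonpositive curvature. \emph{Contemp. Math.} 338, 2003.

\bibitem[Wan]{Wan} M.-T. Wang. Generalized harmonic maps and representations of discrete groups. \emph{Comm. Anal. Geom.} 8, 2000.

\end{thebibliography}

\end{document}
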